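\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Commensurated subsets, germ stabilisers, and hyperbolic subgroups of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a criterion for a finitely generated subgroup of Thompson's group $V$ to be virtually free. We prove that such a subgroup is virtually free unless it contains $\Z^2$ or an infinite locally finite group. In particular $V$ contains no closed hyperbolic surface group, and a hyperbolic group embeds in $V$ if and only if it is virtually free. The same characterisation holds for finitely generated groups that are acylindrically hyperbolic, or Zariski dense in a simple complex algebraic group.\footnote{\textbf{MSC2020:} Primary 20F65, 20F67. Secondary 20E07, 37B05.}
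\end{abstract}

\section{Introduction}

Let $C=\{0,1\}^{\N}$ be the Cantor set. For a finite word $u$, let $[u]$ be the \emph{cylinder} of sequences beginning with $u$. The \emph{prefix replacement} $\tau_{u,v}\colon[u]\to[v]$ is the map $uy\mapsto vy$. \emph{Thompson's group} $V$ consists of the homeomorphisms of $C$ that agree with a prefix replacement near every point. We call a cylinder \emph{singular} for $g\in V$ if the restriction of $g$ to it is not a single prefix replacement. By compactness, each element has finitely many singular cylinders.

Which finitely generated groups embed in $V$? The class contains all finitely generated virtually free groups, and is closed under finite direct products and restricted wreath products with $\Z$ \cite{Rov,BB}. In the other direction, R\"over showed that torsion subgroups of $V$ are locally finite \cite{Rov}. The group $V$ acts properly on a $\operatorname{CAT}(0)$ cube complex \cite{Far,Hug}, so it has no infinite subgroup with property FW. Bleak and Salazar-D\'iaz proved that $\Z*\Z^2$ does not embed in $V$ \cite{BS}. More recently, the geometry of orbit graphs has been used to exclude further groups and to characterise the finitely generated subgroups \cite{HSZ,BDPR}.

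A basic case has, to our knowledge, remained open: does $V$ contain the fundamental group of a closed hyperbolic surface? (See the discussions in \cite{BS,BCR,CH}.) These groups are torsion free, are cubulated, and contain no $\Z^2$. They also occur in close relatives of $V$. They act faithfully by piecewise linear homeomorphisms of the circle \cite{Ghys}; see \cite{DEKK} for recent obstructions to such actions. The orientable ones embed in right-angled Artin groups \cite{CW}, hence in the higher dimensional Brin--Thompson groups \cite{BBM}.

We answer the question negatively, as a consequence of the following alternative.

\begin{thm}\label{t-alternative}
Let $G$ be a finitely generated subgroup of $V$. Then one of the following holds:
\begin{enumerate}[(i)]
\item $G$ is virtually free;
\item $G$ contains $\Z^2$ or an infinite locally finite subgroup.
\end{enumerate}
\end{thm}

A hyperbolic group contains neither $\Z^2$ nor an infinite torsion subgroup. This gives a complete list of the hyperbolic subgroups of $V$.

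\begin{cor}\label{c-hyperbolic}
A hyperbolic group embeds in $V$ if and only if it is virtually free. In particular, the fundamental group of a closed surface of negative Euler characteristic embeds neither in $V$ nor in Thompson's group $T\subset V$.
\end{cor}

\begin{rem}
Both possibilities in (ii) are needed, since $V$ contains $\Z^2$ and the lamplighter group $(\Z/2)\wr\Z$.
\end{rem}

The method also applies to groups with many abelian subgroups. Recall that a group is \emph{acylindrically hyperbolic} if it admits a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osin}.

\begin{thm}\label{t-classes}
Let $G$ be a finitely generated group. Assume that $G$ is acylindrically hyperbolic, or that it is a Zariski dense subgroup of a connected almost simple complex algebraic group. Then $G$ embeds in $V$ if and only if it is virtually free.
\end{thm}

A free product of two non-trivial groups is either infinite dihedral or acylindrically hyperbolic. We therefore obtain the following extension of the theorem of Bleak and Salazar-D\'iaz.

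\begin{cor}
A free product of two non-trivial finitely generated groups embeds in $V$ if and only if both factors are virtually free.
\end{cor}

Theorems \ref{t-alternative} and \ref{t-classes} are both special cases of Theorem \ref{t-main}. Our first step resembles the idea used by Lodha, Matte Bon and Triestino to regularise singular actions \cite{LMBT}. One lets the group act on a space of germs, where the finiteness of the singular set of each element produces a commensurated subset. In \cite{LMBT}, property FW is then used to remove the singularities. In Section \ref{s:germs} such subsets arise from a displacement bound in a tree of germs. This bound shows that $G\subset V$ is virtually free as soon as there is one point near which only finitely many elements of $G$ act trivially. Closely related observations appear in \cite{BB,HSZ}.

The main work is to find such a point, and it is done in Section \ref{s:large}. We show that the dynamics of $G$ can be contracted onto finitely many points. If each point had an infinite germ stabiliser, we could construct, one point at a time, a large subgroup acting trivially near all of them. This subgroup would commute with one of its conjugates. Killing germs by commutators is a technique of Bleak and Salazar-D\'iaz \cite{BS}, and our use of it is also inspired by the work of Le Boudec and Matte Bon on confined subgroups \cite{LBMB}. The new ingredient is a recurrence property of germ stabilisers on a minimal set of tuples (Proposition \ref{p-recurrence}).

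Section \ref{s:classes} verifies the hypotheses of Theorem \ref{t-main} for the three classes of groups above. In Section \ref{s:singular} we show that Corollary \ref{c-hyperbolic} fails once isolated singular points, in the sense of \cite{LMBT}, are allowed.

Two problems are left open. Subgroups of $V$ that are finitely generated have context-free co-word problem \cite{LS}, and Lehnert's conjecture predicts the converse (see \cite{BMN}). By Corollary \ref{c-hyperbolic}, a positive answer to the first question would disprove that conjecture.

\begin{ques}
Do closed hyperbolic surface groups have context-free co-word problem?
\end{ques}

\begin{ques}
Let $G\subset V$ be finitely generated, and assume that it contains no wreath product $A\wr\Z$ with $A$ non-trivial. Is $G$ virtually a subgroup of a direct product of free groups?
\end{ques}

\section{Germs and commensurated subsets}\label{s:germs}

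\subsection{Prefix replacements}

Let $\cV$ be the groupoid of germs of prefix replacements, and let $[g]_x$ denote the germ of $g$ at $x$. The \emph{lag} of a germ $\gamma=[\tau_{u,v}]_x$ is $\ell(\gamma)=|v|-|u|$. It is well defined and additive under composition. We write $\ell(g,x)=\ell([g]_x)$. A germ that fixes its source and has lag zero is trivial. Hence:
\begin{equation}\label{e-abelian}
\text{a commutator of two elements of $V$ fixing $x$ is the identity near $x$.}
\end{equation}

Let $M\subset C$ be closed, and let $A,R\subset C$ be finite. A sequence $(w_n)$ in $V$ \emph{contracts $M$ to $A$ away from $R$} if, for all neighbourhoods $O$ of $R$ and $W$ of $A$, we have $w_n(M\setminus O)\subset W$ for all large $n$.

The \emph{support} $M(h)$ of $h\in V$ is the closure of the set of points moved by $h$. We call $h$ \emph{tame} if the following hold.
\begin{enumerate}[(a)]
\item The set $M(h)$ is clopen.
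\item There are finite sets $A(h),R(h)\subset M(h)$ of fixed points of $h$ such that $(h^n)$ contracts $M(h)$ to $A(h)$ away from $R(h)$.
\item The sequence $h^n(x)$ converges for every $x\in C$.
\end{enumerate}
The only periodic points of a tame element $h$ in $M(h)$ are those of $A(h)\cup R(h)$. In particular, positive powers of $h$ are tame and have the same support. We use the following standard consequence of Brin's theory of revealing pairs.

\begin{thm}[\cite{Brin,SD}, see also \cite{BS,HM}]\label{t-tame}
Every element of $V$ has a positive power that is tame.
\end{thm}

For the rest of this section and in the next one, $G\subset V$ is generated by a finite symmetric set $S$. We fix $d\ge1$ such that no cylinder of length $d$ is singular for an element of $S$, and $|\ell(s,x)|\le d$ for all $s\in S$ and $x\in C$. The \emph{germ stabiliser} $G^0_x$ is the subgroup of elements of $G$ that are the identity near $x$.

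\subsection{The tree of germs}

Fix $x\in C$, and let $\cV_x$ be the set of germs in $\cV$ with source $x$. The group $G$ acts on $\cV_x$ by post-composition, and the stabiliser of the identity germ $1_x$ is $G^0_x$.

Let $\theta\colon C\to C$ be the shift, whose germs belong to $\cV$. Join every $\gamma\in\cV_x$ to $\theta\gamma$ by an edge. The resulting graph is connected, since $\theta^{|v|}[\tau_{u,v}]_x=\theta^{|u|}1_x$. Each vertex has three neighbours, exactly one of which has smaller lag. So there is no cycle, and $\cV_x$ is a trivalent tree.

If $s\in S$ agrees with $\tau_{u,v}$ near the target of $\gamma$, where $|u|=d$, then $\theta^{|v|}s\gamma=\theta^{|u|}\gamma$ and $|v|\le 2d$. Therefore
\begin{equation}\label{e-displacement}
\operatorname{dist}(s\gamma,\gamma)\le 3d\qquad\text{for all } s\in S,\ \gamma\in\cV_x.
\end{equation}
In particular every half-tree $D\subset\cV_x$ is \emph{commensurated}: the set $gD\triangle D$ is finite for all $g\in G$. Moreover its size is bounded independently of $D$. The half-tree rooted at $\theta^n1_x$ consists of the germs that extend without singularity to the cylinder $[x_1\cdots x_n]$, and plays the role of the set of regular germs in \cite{LMBT}.

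\begin{prop}\label{p-tree}
If $G^0_x$ is finite for some $x\in C$, then $G$ is virtually free.
\end{prop}

\begin{proof}
For $\gamma\in\cV_x$ set $B_\gamma=\{g\in G\colon \operatorname{dist}([g]_x,\gamma)\le 3d\}$. These sets have uniformly bounded size, because the fibres of $g\mapsto[g]_x$ are cosets of $G^0_x$. For each $g$, the set of $\gamma$ with $g\in B_\gamma$ is a ball, hence a subtree. By \eqref{e-displacement}, each edge $\{g,sg\}$ of the Cayley graph lies in $B_{[g]_x}$.

Thus $(B_\gamma)$ is a tree decomposition of the Cayley graph, of finite width. A finitely generated group whose Cayley graph has finite tree-width is virtually free, by a theorem of Kuske and Lohrey \cite{KL}.
\end{proof}

\subsection{Contraction to a finite set}

Let $X\subset C$ be the union of the supports of the tame elements of $G$, and let $Y=C\setminus X$. Both sets are $G$-invariant, and $X$ is open. The next two lemmas are close to arguments of Hurtado and Militon \cite{HM}.

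\begin{lem}\label{l-finite}
The set $Y$ is clopen, and $G$ acts on it through a finite quotient.
\end{lem}

\begin{proof}
Let $g=s_n\cdots s_1$ with $s_i\in S$, and let $y\in[u]$. Set $y_i=s_i\cdots s_1(y)$ and $\ell_i=\ell(s_i\cdots s_1,y)$, with $y_0=y$ and $\ell_0=0$. By induction on $n$ we have:
\begin{equation}\label{e-regular}
\text{if $|u|+\ell_i\ge d$ for all $i<n$, then $g|_{[u]}=\tau_{u,v}$ with $|v|=|u|+\ell_n$.}
\end{equation}

We claim that $\ell_n\le d2^d$ when $y\in Y$. Suppose not. Call $i$ a \emph{record} if $\ell_k>\ell_i$ for all $i<k\le n$. For each integer $0\le L<\ell_n$, the last index $i$ with $\ell_i\le L$ is a record, and it satisfies $\ell_i>L-d$. So there are more than $2^d$ records. Hence there are two records $i<j$ such that $y_i$ and $y_j$ lie in the same cylinder $[w]$ of length $d$.

By \eqref{e-regular}, the element $f=s_j\cdots s_{i+1}$ maps $[w]$ by a prefix replacement onto a longer cylinder. That cylinder contains $y_j$, so it is strictly contained in $[w]$. Every positive power of $f$ then has a single fixed point in $[w]$. Thus $[w]$ lies in the support of a tame power of $f$. This contradicts $y_i\in Y$ and proves the claim.

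Applying the claim to inverses, we get $|\ell(g,y)|\le D:=d2^d$ for all $g\in G$ and $y\in Y$. Let $U$ be the union of the cylinders of length $d+D$ that meet $Y$. By \eqref{e-regular}, every $g\in G$ maps each of them by a prefix replacement onto a cylinder of length at most $d+2D$. So there are finitely many restrictions $g|_U$, and the subgroup acting trivially on $U$ has finite index.

In particular, each tame $h\in G$ has a positive power that is trivial on the open set $U$, so that $M(h)\cap U=\varnothing$. Hence $U=Y$.
\end{proof}

\begin{rem}\label{r-torsion}
If $G$ is a torsion group then $Y=C$, so $G$ is finite. This is R\"over's theorem that torsion subgroups of $V$ are locally finite.
\end{rem}

\begin{lem}\label{l-contraction}
There are finite sets $A,R\subset X$ and a sequence $(w_n)$ in $G$ that contracts $X$ to $A$ away from $R$.
\end{lem}

\begin{proof}
By Lemma \ref{l-finite} the set $X$ is compact, so it is a finite union of supports of tame elements. We add these supports one at a time, starting from the empty set and the constant sequence $1$.

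Suppose that $M\subset X$ is clopen, that each $w_n$ is the identity outside $M$, and that $(w_n)$ contracts $M$ to $A\subset X$ away from $R\subset X$. Let $h\in G$ be tame. For each $k$ choose $n_k$ so large that $h^kw_{n_k}$ maps the points of $M$ at distance at least $1/k$ from $R$ into the $1/k$-neighbourhood of $h^k(A)$.

Outside $M$ we have $h^kw_{n_k}=h^k$. Hence $h^kw_{n_k}$ is the identity outside $M\cup M(h)$, and this sequence contracts $M\cup M(h)$ to $A(h)\cup\{\lim_k h^k(a)\colon a\in A\}$ away from $R\cup R(h)$.
\end{proof}

\section{Large subgroups and germ stabilisers}\label{s:large}

\subsection{The criterion}

For an element $a$ of a group $G$, let $Z^\infty(a)$ be the subgroup of elements of $G$ that commute with some positive power of $a$. It does not change when $a$ is replaced by a positive power.

\begin{dfn}\label{d-large}
A \emph{largeness structure} on a group $G$ consists of a family of subgroups, called \emph{large}, and of a conjugation-invariant subset $\cN\subset G$, with the following properties.
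\begin{enumerate}[(L1)]
\item If $H$ is large, then so are its conjugates, its overgroups in $G$, its finite index subgroups and its commutator subgroup. Moreover $H$ contains a finitely generated large subgroup.
\item Every infinite subgroup meets $\cN$. If $P\subset\cN$ is finite and a subgroup $H$ meets $gPg^{-1}$ for every $g\in G$, then $H$ is large.
\item Every large subgroup contains an element $a$ such that $Z^\infty(a)$ is not large.
\end{enumerate}
\end{dfn}

The example to keep in mind is a closed hyperbolic surface group. There the large subgroups are the non-cyclic ones, and $\cN=G\setminus\{1\}$.

\begin{thm}\label{t-main}
Let $G\subset V$ be a finitely generated group admitting a largeness structure. Then $G^0_x$ is finite for some $x\in C$. In particular $G$ is virtually free.
\end{thm}

The last assertion follows from the first by Proposition \ref{p-tree}. For the rest of the section we assume, for a contradiction, that $G^0_x$ is infinite for every $x$. Then $G$ is infinite, so $X\neq\varnothing$ by Lemma \ref{l-finite}.

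For a tuple $T=(t_1,\dots,t_k)\in X^k$, write $|T|=\{t_1,\dots,t_k\}$. Let $G(T)=G(t_1,\dots,t_k)$ be the subgroup of elements of $G$ that are the identity on $Y$ and on a neighbourhood of $|T|$. Then $G(gT)=gG(T)g^{-1}$. Also, an element of $G(T)$ belongs to $G(T')$ for all $T'$ close to $T$.

\begin{lem}\label{l-confined}
Let $\mathcal K\subset X^k$ be closed and $G$-invariant. If $G(T)$ meets $\cN$ for every $T\in\mathcal K$, then $G(T)$ is large for every $T\in\mathcal K$.
\end{lem}

\begin{proof}
By compactness there is a finite set $P\subset\cN$ that meets $G(T)$ for every $T\in\mathcal K$. Since $P$ meets $G(g^{-1}T)$, the group $G(T)$ meets $gPg^{-1}$ for every $g$. Apply (L2).
\end{proof}

For $x\in X$, the group $G(x)$ has finite index in $G^0_x$ by Lemma \ref{l-finite}. So it is infinite and meets $\cN$. Lemma \ref{l-confined} gives:
\begin{equation}\label{e-base}
G(x)\text{ is large for every }x\in X.
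\end{equation}

\subsection{Recurrence on a minimal set of tuples}

Fix $A$, $R$ and $(w_n)$ as in Lemma \ref{l-contraction}.

\begin{lem}\label{l-tuples}
There are $m\ge1$ and a minimal non-empty closed $G$-invariant set $\cT\subset X^m$ such that every $T\in\cT$ has the following properties.
\begin{enumerate}[(i)]
\item The entries of $T$ are distinct.
\item For every neighbourhood $W$ of $|T|$ there is $u\in G$ with $u(A\cup R)\subset W$.
\item Some sequence in $G$ contracts $X$ to $|T|$ away from $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a tuple enumerating $A\cup R$, and a minimal set contained in its orbit closure. Property (ii) holds on this set. For $i\ne j$ the condition $t_i=t_j$ is closed and invariant, so on the minimal set it holds everywhere or nowhere. Deleting repeated coordinates gives a minimal set $\cT$ satisfying (i) and (ii).

For (iii), let $W_k$ and $O_k$ be the open $1/k$-neighbourhoods of $|T|$ and of $R$. Choose $u_k$ with $u_k(A)\subset W_k$, and then $n_k$ with $w_{n_k}(X\setminus O_k)\subset u_k^{-1}(W_k)$. The sequence $(u_kw_{n_k})$ is as required.
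\end{proof}

We will use B.~H.~Neumann's lemma \cite{Neu}: if a group is a finite union of left cosets of subgroups, then one of these subgroups has finite index.

\begin{prop}\label{p-recurrence}
Let $T=(t_1,\dots,t_m)\in\cT$, let $1\le j\le m$, and let $W$ be an open neighbourhood of $T$ in $X^m$. Then the set
\[\cA=\{b\in G(t_j)\colon bT\in W\}\]
generates a large subgroup.
\end{prop}

\begin{proof}
Let $(v_n)$ contract $X$ to $|T|$ away from $R$. Passing to a subsequence, we assume that $v_n^{-1}T$ converges to some $T'=(t'_1,\dots,t'_m)\in\cT$.

Let $I\subset\{1,\dots,m\}$ be maximal among the sets containing $j$ for which the group $H=G((t'_i)_{i\in I})$ is large. Such sets exist by \eqref{e-base}.

\begin{claim}\label{c-infinite}
For $i\notin I$, the $H$-orbit of $t'_i$ is infinite.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise the stabiliser of $t'_i$ in $H$ has finite index, so its commutator subgroup is large by (L1). By \eqref{e-abelian} this commutator subgroup acts trivially near $t'_i$. This contradicts the maximality of $I$.
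\end{proof}

Set
\[\Omega=\{h\in H\colon h(t'_i)\notin R\text{ for all }i\notin I\}.\]
By Claim \ref{c-infinite}, the set $H\setminus\Omega$ is a finite union of left cosets of infinite index subgroups of $H$.

For $h\in H$ write $h_n=v_nhv_n^{-1}$. If $i\in I$ and $n$ is large, then $h$ is the identity near $v_n^{-1}(t_i)$, so $h_n$ is the identity near $t_i$. In particular $h_n\in G(t_j)$ for large $n$.

For a permutation $\sigma$ of $\{1,\dots,m\}$, let $\iota_\sigma$ be the corresponding permutation of the coordinates of $X^m$. It commutes with the action of $G$.

\begin{claim}\label{c-permutation}
After passing to a subsequence, for each $h\in\Omega$ there is a permutation $\sigma(h)$ such that $h_nT\to\iota_{\sigma(h)}T$.
\end{claim}

\begin{proof}[Proof of claim]
For $i\in I$ we have $h_n(t_i)=t_i$ for large $n$. For $i\notin I$, the points $hv_n^{-1}(t_i)$ converge to $h(t'_i)\notin R$, so their images $h_n(t_i)$ under $v_n$ approach $|T|$.

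Thus every accumulation point of $(h_nT)$ has all its entries in $|T|$. It also belongs to $\cT$, so its entries are distinct, and it is a permutation of $T$. Since $\Omega$ is countable, a diagonal extraction concludes.
\end{proof}

Let $\Omega_\sigma=\{h\in\Omega\colon\sigma(h)=\sigma\}$.

\begin{claim}\label{c-return}
If $h,h'\in\Omega_\sigma$, then $v_nh^{-1}h'v_n^{-1}\in\langle\cA\rangle$ for all large $n$.
\end{claim}

\begin{proof}[Proof of claim]
Let $Q$ be the closure of the $G(t_j)$-orbit of $T$. Then $\iota_\sigma Q$ is the closure of the $G(t_j)$-orbit of $\iota_\sigma T$. By Claim \ref{c-permutation} we have $\iota_\sigma T\in Q$, hence $\iota_\sigma Q\subset Q$. As $\iota_\sigma$ has finite order, $\iota_\sigma Q=Q$, and in particular $T\in\iota_\sigma Q$.

So there is $c\in G(t_j)$ with $c\,\iota_\sigma T\in W$. For large $n$ both $ch_n$ and $ch'_n$ belong to $\cA$. The claim follows, since $(ch_n)^{-1}(ch'_n)=v_nh^{-1}h'v_n^{-1}$.
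\end{proof}

Let $L_\sigma$ be the subgroup generated by the elements $h^{-1}h'$ with $h,h'\in\Omega_\sigma$. Then $\Omega_\sigma$ lies in one left coset of $L_\sigma$. So $H$ is covered by one coset of each $L_\sigma$ together with finitely many cosets of infinite index subgroups. By Neumann's lemma, some $L_\sigma$ has finite index in $H$.

By (L1), this $L_\sigma$ contains a finitely generated large subgroup $L$. Claim \ref{c-return} gives $v_nLv_n^{-1}\subset\langle\cA\rangle$ for large $n$. Hence $\langle\cA\rangle$ is large.
\end{proof}

\subsection{Proof of the criterion}

\begin{prop}\label{p-all}
For every $1\le k\le m$ and every $T=(t_1,\dots,t_m)\in\cT$, the group $G(t_1,\dots,t_k)$ is large.
\end{prop}

\begin{proof}
The case $k=1$ is \eqref{e-base}. Assume the statement for some $k<m$, and take $T\in\cT$. By (L3) there is $a\in G(t_1,\dots,t_k)$ such that $Z^\infty(a)$ is not large. Replacing $a$ by a power, we assume that it is tame.

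The tuples $a^nT$ converge to a tuple in $\cT$ that is fixed by $a$ and has the same first $k$ entries as $T$. We replace $T$ by this limit. Now $a$ is the identity on open neighbourhoods $W_1,\dots,W_k$ of $t_1,\dots,t_k$ in $X$, and $a(t_{k+1})=t_{k+1}$.

Apply Proposition \ref{p-recurrence} with $j=k+1$ and $W=W_1\times\dots\times W_k\times X^{m-k}$. Since $\langle\cA\rangle$ is large, it is not contained in $Z^\infty(a)$. So there is $b\in G(t_{k+1})\setminus Z^\infty(a)$ with $b(t_i)\in W_i$ for all $i\le k$. Consider the commutators
\[c_n=a^{-n}b^{-1}a^nb,\qquad n\ge1.\]
Near $t_i$, for $i\le k$, both $a^{-n}$ and $b^{-1}a^nb$ are the identity. Near $t_{k+1}$ we have $b^{-1}a^nb=a^n$, because $a$ fixes this point and $b$ is trivial near it. Both $a$ and $b$ are trivial on $Y$. Hence $c_n\in G(t_1,\dots,t_{k+1})$.

If $c_n=c_{n'}$, then $b$ commutes with $a^{n-n'}$. So the $c_n$ are pairwise distinct. The group $G(t_1,\dots,t_{k+1})$ is therefore infinite, and it meets $\cN$.

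The set of tuples in $\cT$ for which $G(t_1,\dots,t_{k+1})$ meets $\cN$ is open and invariant. We have shown that it is non-empty, so by minimality it is all of $\cT$. Lemma \ref{l-confined}, applied to the projection of $\cT$ to the first $k+1$ coordinates, completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Take $T\in\cT$. By Proposition \ref{p-all} and (L1), the group $G(T)$ contains a finitely generated large subgroup $B$. Being finitely generated, $B$ acts trivially on a whole neighbourhood of $|T|$. By Lemma \ref{l-tuples}(ii), after conjugating $B$ we may assume that it acts trivially on $Y$ and on an open neighbourhood $U$ of $A\cup R$.

For large $n$ we have $w_n(X\setminus U)\subset U$. Then $B$ is supported in $X\setminus U$, while $w_nBw_n^{-1}$ is supported in $U$, so the two groups commute. Thus, for every $a\in B$, the group $Z^\infty(a)$ contains the large subgroup $w_nBw_n^{-1}$. This contradicts (L3).
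\end{proof}

\section{Three classes of groups}\label{s:classes}

\subsection{Groups with small abelian subgroups}

\begin{proof}[Proof of Theorem \ref{t-alternative}]
Assume that $G$ contains neither $\Z^2$ nor an infinite locally finite subgroup. We may assume that $G$ is not virtually cyclic, where finite groups count as virtually cyclic. By Remark \ref{r-torsion}, every torsion subgroup of $G$ is finite. For $a\in G$ of infinite order, consider the subgroup
\[E(a)=\{b\in G\colon ba^nb^{-1}=a^{n'}\text{ for some }n,n'\ne0\}.\]

We first show that $E(a)$ is virtually cyclic. We may assume that $a$ is tame. For every $n\neq 0$, the non-empty finite set $F=A(a)\cup R(a)$ is the set of fixed points of $a^n$ at which its germ is non-trivial. So $E(a)$ preserves $F$, and the stabiliser $E_0$ in $E(a)$ of a point $x\in F$ has finite index.

The map $\ell(\cdot,x)\colon E_0\to\Z$ is a homomorphism that does not vanish on $a$. Let $b$ be in its kernel, with $ba^nb^{-1}=a^{n'}$. Comparing lags gives $n=n'$. If $b$ had infinite order, then $b$ and $a^n$ would generate $\Z^2$. So the kernel is torsion, hence finite, and $E(a)$ is virtually cyclic.

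Declare a subgroup large if it is not virtually cyclic, and let $\cN$ be the set of elements of infinite order. Every infinite subgroup meets $\cN$. Property (L3) holds because $Z^\infty(a)\subset E(a)$.

In (L1), only the last two assertions need an argument. Let $H$ be large and take $a\in H\cap\cN$. There is $b\in H\setminus E(a)$, and then $\langle a,b\rangle$ is a finitely generated large subgroup. If $[H,H]$ were finite, then for each $b\in H$ the commutators $a^{-n}b^{-1}a^nb$ would repeat, giving $H\subset E(a)$. If $[H,H]$ were infinite and virtually cyclic, we would have $H\subset E(a')$ for any $a'\in[H,H]\cap\cN$. Both are impossible, so $[H,H]$ is large.

Finally, let $P\subset\cN$ be finite, and suppose that a virtually cyclic subgroup $H$ meets every conjugate of $P$. Take $a\in H\cap\cN$. Every conjugate of $\langle a\rangle$ is commensurable with $\langle p\rangle$ for some $p\in P$. So these conjugates fall into finitely many commensurability classes, and $E(a)$ has finite index in $G$. This is a contradiction, which proves (L2). Theorem \ref{t-main} now applies.
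\end{proof}

\subsection{Acylindrically hyperbolic groups}

Let $G$ act acylindrically and non-elementarily on a hyperbolic space with base point $o$, and let $\Lambda$ be the limit set. We recall three standard facts.
\begin{enumerate}[(a)]
\item A subgroup of $G$ has bounded orbits, or is virtually cyclic and contains a loxodromic element, or is \emph{non-elementary}, that is, contains infinitely many independent loxodromic elements \cite[Theorem 1.1]{Osin}. A non-elementary subgroup contains a free group of rank two whose non-trivial elements are loxodromic.
\item For $a$ loxodromic, the stabiliser of its pair of endpoints $\{a^+,a^-\}$ is virtually cyclic. For independent loxodromic elements, these stabilisers have finite intersection \cite[\S6.1]{DGO}.
\item Loxodromic elements have north--south dynamics on $\Lambda$. Every non-empty open subset of $\Lambda$ contains both endpoints of infinitely many independent loxodromic elements (see \cite{Ham}).
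\end{enumerate}
By (b) and (c), the pointwise stabiliser of a non-empty open subset of $\Lambda$ is finite. In particular the kernel $K$ of the action on $\Lambda$ is finite.

\begin{prop}\label{p-acyl}
The non-elementary subgroups and the set $\cN=G\setminus K$ form a largeness structure on $G$.
\end{prop}

\begin{proof}
Property (L1) follows from (a), since finite index subgroups and the commutator subgroup of a free group of rank two are not cyclic. For (L3) take $a$ loxodromic. Then $Z^\infty(a)$ preserves $\{a^+,a^-\}$, so it is virtually cyclic. It remains to check the second part of (L2).

We first show that an element $p$ fixing pointwise a non-empty open set $U\subset\Lambda$ belongs to $K$. Choose a loxodromic $a$ with $a^+\in U$, and a non-empty open set $U_0$ whose closure avoids $a^-$. For large $n$ we have $a^nU_0\subset U$, so $a^{-n}pa^n$ lies in the finite pointwise stabiliser of $U_0$. Hence one element $p'$ equals $a^{-n}pa^n$ for infinitely many $n$. It fixes $a^{-n}U$ pointwise for all these $n$, so it fixes $\Lambda\setminus\{a^-\}$ pointwise. Thus $p'\in K$, and $p\in K$.

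Now let $P\subset\cN$ be finite, and let $H$ meet every conjugate of $P$. The fixed sets in $\Lambda$ of the elements of $P$ are closed and nowhere dense. So there is a non-empty open set $U\subset\Lambda$ with $pU\cap U=\varnothing$ for all $p\in P$.

Suppose that $H$ has bounded orbits. Choose $g_n\in G$ with $g_no\to\xi\in U$. Some $p\in P$ satisfies $g_n^{-1}pg_n\in H$ for infinitely many $n$. For these $n$ the distance between $pg_no$ and $g_no$ is bounded, so $p\xi=\xi$. This is a contradiction.

Suppose that $H$ is virtually cyclic and contains a loxodromic element $a$. Then $H$ preserves $\{a^+,a^-\}$. By (c) there is $g\in G$ with $g\{a^+,a^-\}\subset U$. Some $p\in P$ satisfies $g^{-1}pg\in H$, so $p$ preserves $g\{a^+,a^-\}$. This is again a contradiction. By (a), the group $H$ is non-elementary.
\end{proof}

\subsection{Zariski dense subgroups}

\begin{prop}\label{p-linear}
Let $G$ be Zariski dense in a connected almost simple complex algebraic group $\mathbf G$. The Zariski dense subgroups of $G$ and the set $\cN$ of non-central elements form a largeness structure on $G$.
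\end{prop}

\begin{proof}
Since $\mathbf G$ is connected and perfect, density passes to finite index subgroups and to commutator subgroups. By a theorem of Tits \cite{Tits}, every dense subgroup contains a dense free subgroup of rank two. This gives (L1).

For (L3), take $a$ of infinite order. The identity component of the Zariski closure of $\langle a\rangle$ has positive dimension, and it is centralised by $Z^\infty(a)$. So $Z^\infty(a)$ is not dense.

The centre of $\mathbf G$ is finite, so every infinite subgroup meets $\cN$. Let $H\subset G$ have Zariski closure $\mathbf H\ne\mathbf G$. A non-central element $p$ normally generates a dense subgroup of $\mathbf G$. Hence $\{g\in\mathbf G\colon gpg^{-1}\in\mathbf H\}$ is a proper closed subset. As $\mathbf G$ is irreducible, finitely many such sets cannot cover $G$. This proves (L2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-classes}]
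Finitely generated virtually free groups embed in $V$ \cite{Rov,BB}. The converse follows from Theorem \ref{t-main} and Propositions \ref{p-acyl} and \ref{p-linear}.
\end{proof}

\section{Actions with isolated singularities}\label{s:singular}

Following \cite{LMBT}, call $x\in C$ a \emph{singular point} of a homeomorphism $g$ if $[g]_x\notin\cV$. The homeomorphisms with finitely many singular points form a group containing $V$. Corollary \ref{c-hyperbolic} does not extend to it.

\begin{prop}
There is an involution $t$ of $C$ with at most two singular points such that $\langle V,t\rangle$ contains the fundamental group of the closed orientable surface of genus two.
\end{prop}

\begin{proof}
Let $F$ be free on $a,b$, and let $c=aba^{-1}b^{-1}$. Let $\Xi$ be the space of sequences that are either infinite reduced words in $a^{\pm1},b^{\pm1}$, or of the form $f\#y$, with $f$ a finite reduced word and $y\in C$. The group $F$ acts on $\Xi$ by left multiplication.

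The space $\Xi$ is the set of infinite paths from a root in a finite directed graph with all out-degrees at least two. Encode the edges leaving each vertex by a complete binary prefix code. This identifies $\Xi$ with $C$. Each generator of $F$ locally replaces a path by another one with the same terminal vertex, so $F\subset V$.

Let $c^\pm=c^{\pm1}c^{\pm1}\cdots\in\Xi$, and let $N$ be the set of sequences beginning with the word $c$. Then $D=N\setminus cN$ is a compact open fundamental domain for $\langle c\rangle$ on $\Xi\setminus\{c^\pm\}$, and $c^nD\to c^\pm$ as $n\to\pm\infty$. Write $D=D_0\sqcup D_1$ with $D_0=c\#C$.

Both pieces are non-empty and clopen, so there is a homeomorphism $\varphi\colon D_0\to D_1$ with germs in $\cV$. Define $t$ to be $c^n\varphi c^{-n}$ on $c^nD_0$ and $c^n\varphi^{-1}c^{-n}$ on $c^nD_1$, and set $t(c^\pm)=c^\pm$. Then $t$ is a continuous involution that commutes with $c$, and it has no singular point other than $c^\pm$.

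Let $B_i=\bigcup_{n\in\Z}c^nD_i$ for $i=0,1$. These sets are disjoint, invariant under $c$, and exchanged by $t$. The sets $f\#C$, for $f\in F$, are pairwise disjoint. Hence for $f\in F\setminus\langle c\rangle$ we have $fB_0\subset B_1$, and so $tft\,B_1\subset B_0$. Since $\langle c\rangle$ has infinite index in $F$, the ping-pong lemma for amalgamated products gives $\langle F,tFt\rangle\cong F*_{\langle c\rangle}F$. This is the required surface group.
\end{proof}

\end{document}
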